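\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\conf}{Conf}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\cp}{^{\wedge}_{p}}
\newcommand{\Z}{\mathbb{Z}}

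\begin{document}
\begin{center}\LARGE{Equivariant embedding calculus and\\ the Sullivan conjecture for embedding spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.3cm}

\begin{quote}
\textsc{Abstract}. We extend the multiple disjunction Theorem of Goodwillie and Klein and the convergence Theorem of Goodwillie and Weiss to manifolds with an action of a finite group $G$. The resulting tower converges to the $G$-space of embeddings on the fixed points of every subgroup, if the fixed point manifolds have codimension at least three. We use it to prove a Sullivan conjecture for embedding spaces. For a $p$-group $G$, and under a simple connectivity hypothesis on the target, each $p$-completed component of the space of equivariant embeddings is a component of the homotopy fixed points of the corresponding $p$-completed space of ordinary embeddings. We also show that in arbitrary codimension the limit of the classical tower agrees, on mod $p$ homotopy groups, with the homotopy fixed points of an embedding space.
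\end{quote}

\section*{Introduction}

Embedding calculus describes the space $\Emb(M,N)$ of smooth embeddings in terms of configuration spaces. Its tower of approximations was constructed by Weiss \cite{We}. Goodwillie and Weiss \cite{GW} proved that the tower converges in codimension at least three, using the multiple disjunction Theorem of Goodwillie and Klein \cite{GK}. If a finite group $G$ acts on $M$ and $N$, then it acts on $\Emb(M,N)$ by conjugation, and the fixed points form the space $\Emb^G(M,N)$ of equivariant embeddings. The classical theory describes the underlying space, and gives no direct information about these fixed points.

A first step towards an equivariant theory was taken by Dotto in \cite{Do1}. He proved a Blakers-Massey Theorem for cubes indexed by a finite $G$-set $J$, and applied it to configuration spaces. This is the case of multiple disjunction where the submanifolds are points. In \cite[\S2.3]{Do1} he suggests that there should be a theorem for submanifolds of higher dimension. He also observes that his range is limited by the connectivity of the fixed point manifolds, so that it does not grow with the number of orbits of $J$. Convergence of a tower requires a range which does grow. In this paper we prove such a range in all dimensions, we deduce convergence, and we use the tower to compare the fixed points of $\Emb(M,N)$ with its homotopy fixed points.

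Throughout, $G$ is finite, manifolds and actions are smooth, and $N$ is a $G$-manifold without boundary. For a subgroup $K$ we write $n_K$ for the least dimension of a component of $N^K$, and $N_K$ for the set of points with isotropy group exactly $K$. We call $G\times_K(D^q\times D(W))$ a $G$-handle of index $q$, where $K$ acts trivially on $D^q$ and orthogonally on $W$. Every compact $G$-manifold is built from such handles. The first result is proved in \S\ref{secJ}.

\begin{theorem*}[Equivariant multiple disjunction]
Let $P$ be a compact $G$-manifold, and let $\{Q_j\}_{j\in J}$ be disjoint families of handles attached to $P$ and permuted by $G$. Let $q_K$ be the largest index of a handle with a $K$-fixed point, and suppose that $q_K\leq n_K-3$. If $|J/H|\geq 2$, the $J$-cube $U\mapsto\Emb(P\cup\bigcup_{j\notin U}Q_j,N)$ is
\[\min_{K\leq H}\big\{3-n_K+|J/H|(n_K-q_K-2)-\ell(K,H)\big\}\]
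cartesian on $H$-fixed points. Here $K$ runs over the subgroups which fix a point of some handle, and $\ell(K,H)$ is the greatest length of a chain of subgroups from $K$ to $H$.
\end{theorem*}

In \S\ref{sectower} we define a tower of $G$-spaces $T_k\Emb(M,N)$, by approximating $M$ with at most $k$ orbits of representation discs. Let $M$ be compact and put $m_K=\dim M^K$. The pair $(M,N)$ has \emph{codimension three on fixed points} if for every $K$ either $M^K$ is finite or $m_K\leq n_K-3$. The following is proved in \S\ref{secconv}, where $m_K$ is replaced by a handle dimension.

\begin{theorem*}[Equivariant convergence]
Suppose that $(M,N)$ has codimension three on fixed points, and that $k\geq 1$ is at least the cardinality of each finite $M^K$. On $H$-fixed points the map $\Emb(M,N)\to T_k\Emb(M,N)$ is
\[\min_{\substack{K\leq H\\ M^K\text{ infinite}}}\big\{k(n_K-m_K-2)-m_K+1\big\}\]
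connected. In particular $\Emb(M,N)\to T_\infty\Emb(M,N)$ is an equivalence of $G$-spaces.
\end{theorem*}

For the trivial group this is the range of \cite[2.5]{GW}. No gap hypothesis between different fixed point sets is required.

We now come to our main application. The generalized Sullivan conjecture, proved by Carlsson \cite{Ca}, Dwyer, Miller and Neisendorfer \cite{DMN} and Lannes \cite{La} following Miller \cite{Mi}, says that $(X^G)\cp\to(X\cp)^{hG}$ is an equivalence for a $p$-group $G$ and a finite dimensional $G$-complex $X$. Embedding spaces are rarely finite dimensional, and for infinite dimensional $G$-spaces the statement is false, as $EG$ shows. We prove in \S\ref{seccomp} that it holds for embedding spaces, one component at a time. A subscript $e$ denotes the path component of $e$.

\begin{theorem*}[Sullivan conjecture for embedding spaces]
Let $G$ be a finite $p$-group, and let $(M,N)$ have codimension three on fixed points. Suppose that $N$ is simply connected, of dimension at least three, and the interior of a compact $G$-manifold. Suppose that for every isotropy group $K$ of $M$ the components of $N_K$ are simply connected and are not surfaces. Then for every equivariant embedding $e$ the map
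\[\big(\Emb^G(M,N)_e\big)\cp\longrightarrow\Big(\big(\Emb(M,N)_e\big)\cp\Big)^{hG}\]
is an equivalence onto a path component.
\end{theorem*}

Thus the $p$-adic homotopy type of each component of $\Emb^G(M,N)$ can be read off from the homotopy coherent action on the space of ordinary embeddings. There is no hypothesis on the fundamental group of $M$ or of its strata. The theorem does not assert that every homotopy fixed point comes from an equivariant embedding. In \S\ref{secmodp} we prove a version for mod $p$ homotopy groups which only asks the strata to be $\pi_1$-injective in $N$. It has the following consequence for the classical tower, including the low codimensions where that tower need not converge.

\begin{cor*}
Let $M$ be a compact manifold and let $N$ be a manifold of dimension different from two. Let $V$ be a representation of a finite $p$-group $G$, with $V^G=0$ and $\dim N+\dim V\geq\dim M+3$. There is a natural map
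\[T_\infty\Emb(M,N)\longrightarrow\Emb(M,N\times V)^{hG}\]
which is an isomorphism on $\pi_n(-;\Z/p)$ for $n\geq 3$, at every basepoint.
\end{cor*}

We use the theorem of Goodwillie and Klein and the finite dimensional Sullivan conjecture as inputs, and we do not reprove them. Studying $G$-manifolds one stratum at a time is an old method, see Bierstone \cite{Bi} for immersions and Browder and Quinn \cite{BQ} for surgery. It was recently applied to spaces of $h$-cobordisms in \cite{GIMM}. Our tower is modelled on the enriched tower of Boavida de Brito and Weiss \cite{BW}, and categories of representation discs appear in Horev's factorization homology \cite{Ho}. The induction in \S\ref{secconv} adapts the handle splitting argument of \cite[3.1]{GW}. An equivariant calculus of homotopy functors is developed in \cite{Do2}, and an isovariant Blakers-Massey Theorem in \cite{KY}. Neither of these concerns spaces of embeddings.

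\tableofcontents

\section{Preliminaries on cubes and equivariant manifolds}

\subsection{Cubes and equivariant homotopy limits}

Spaces are unbased. A map is $c$-connected if all its homotopy fibers are $(c-1)$-connected, where $(-1)$-connected means non-empty. A cube is $c$-cartesian if the map from its initial vertex to the homotopy limit of the other vertices is $c$-connected. We regard a map of $r$-cubes as an $(r+1)$-cube. The following facts about maps of $r$-cubes $X\to Y\to Z$ are from \cite[1.6, 1.8, 1.18]{Go}.
\begin{enumerate}[label=(C\arabic*)]
\item If $X\to Y$ and $Y$ are $c$-cartesian, so is $X$. If $X$ is $c$-cartesian and $Y$ is $(c+1)$-cartesian, then $X\to Y$ is $c$-cartesian.
\item If $X\to Y$ and $Y\to Z$ are $c$-cartesian, so is $X\to Z$. If $X\to Z$ is $c$-cartesian and $Y\to Z$ is $(c+1)$-cartesian, then $X\to Y$ is $c$-cartesian.
\item If $Y$ is $c$-cartesian, and the cube of homotopy fibers over each point of the initial vertex of $Y$ is $c$-cartesian, then $X$ is $c$-cartesian.
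\end{enumerate}
A cube which is constant in one direction is cartesian, and so is a product of such cubes. In particular, for $r\geq 2$, an $r$-cube of the form $S\mapsto\prod_{i\in S}A_i$ is cartesian.

Let $J$ be a finite $G$-set and let $\mathcal{P}(J)$ be its poset of subsets. We consider contravariant diagrams $Y\colon\mathcal{P}(J)^{op}\to\Top$ with a $G$-structure, that is with natural maps $g\colon Y_T\to Y_{gT}$ which compose as in $G$. Taking complements turns these into the $J$-cubes of \cite{Do1}. For an $H$-invariant subposet $\Delta$ we write $Y[\Delta]$ for the Bousfield-Kan homotopy limit of $Y$ over $\Delta$, with $H$ acting by conjugation. Let $\partial T$ be the poset of proper subsets of $T$. The cube is \emph{$c$-cartesian on $H$-fixed points} if $Y_J^H\to Y[\partial J]^H$ is $c$-connected.

The space $Y[\partial J]^H$ involves all the subsets of $J$, and not only the invariant ones. The next lemma accounts for the difference. We write $H_S$ for the stabilizer in $H$ of a subset $S$.

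\begin{lemma}\label{orbits}
Let $T\subset J$ be $H$-invariant, and let $\Delta_0$ be the poset of subsets of $T$ which miss at least one $H$-orbit of $T$.
\begin{enumerate}[label=\roman*)]
\item Restriction gives an equivalence $Y[\Delta_0]^H\simeq\holim_S Y_S^H$, where $S$ runs over the proper $H$-invariant subsets of $T$.
\item The map $Y[\partial T]^H\to Y[\Delta_0]^H$ is a finite composite of homotopy base changes of maps $Y_S^{H_S}\to Y[\partial S]^{H_S}$, where $S$ is a proper subset of $T$ which meets every $H$-orbit of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $S\mapsto H\cdot S$ is an equivariant retraction of $\Delta_0$ onto the poset $\Delta_0^H$ of proper invariant subsets. It induces a section of $Y[\Delta_0]\to Y[\Delta_0^H]$. The natural transformation $S\subset H\cdot S$ induces a homotopy between the other composite and the identity, and this homotopy is equivariant because it is natural. Since $H$ acts trivially on $\Delta_0^H$, fixed points commute with the homotopy limit over it. This proves i).

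For ii), pass from $\Delta_0$ to $\partial T$ by adding one $H$-orbit of subsets at a time, in order of increasing cardinality. Suppose that $\Delta'$ is obtained from $\Delta$ by adding the orbit of $S$. A chain in $\Delta'$ which is not in $\Delta$ has a translate of $S$ as its largest element. Hence there is a pullback square
\[\xymatrix@R=15pt{Y[\Delta']^H\ar[r]\ar[d]&Y[\mathcal{P}(S)]^{H_S}\ar[d]\\
Y[\Delta]^H\ar[r]&Y[\partial S]^{H_S}}\]
The right-hand map is a fibration. Indeed, adding one orbit of chains at a time writes it as a composite of base changes of maps $\map(D^n,Z)\to\map(S^{n-1},Z)$. Finally $Y_S\to Y[\mathcal{P}(S)]$ is an $H_S$-equivalence, as $S$ is the largest element of $\mathcal{P}(S)$.
\end{proof}

\subsection{Equivariant handles and embeddings}

Embedding spaces carry the weak $C^\infty$ topology. We use equivariant collars, tubular neighborhoods and isotopy extension, which are obtained from their usual proofs by choosing invariant metrics and averaging vector fields (see \cite[Ch.~VI]{Br}). Corners are rounded without further mention. For a compact $G$-manifold $P$, restriction to the interior is a $G$-equivalence on embedding spaces, and we identify the two. If $N^K$ is empty we set $n_K=\infty$, and the corresponding terms in our ranges are infinite. The minimum of the empty set is $\infty$.

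\begin{defn}
A $G$-handle of type $K$ and index $q$ is a $G$-manifold $Q=G\times_K(D^q\times D(W))$, where $W$ is an orthogonal $K$-representation and $K$ acts trivially on $D^q$. It is attached along $\partial_0Q=G\times_K(S^{q-1}\times D(W))$, and its core is $G/K\times D^q$. A $G$-handlebody is a $G$-manifold built from the empty set by attaching finitely many $G$-handles.
\end{defn}

Restricted to a subgroup $H$, a $G$-handle is a disjoint union of $H$-handles of the same index. If a handle of index $q$ in $M$ has a $K$-fixed point, then $q\leq\dim M^K$. Wasserman's handles \cite{Wa} allow a non-trivial action on $D^q$. The more special ones used here come from the special Morse functions of Mayer \cite{Ma}, see also \cite{BL}. We recall why they suffice.

\begin{lemma}\label{handles}
Every compact $G$-manifold is a $G$-handlebody.
\end{lemma}

\begin{proof}
We show that a compact $G$-triad $(X;\partial_0X,\partial_1X)$ is obtained from a collar on $\partial_0X$ by attaching $G$-handles, by induction on the number of orbit types. Let $K$ be a maximal isotropy group. The points with isotropy conjugate to $K$ form a compact neat submanifold $X_{(K)}$, which is a covering of the triad $X_{(K)}/G$. Choose a handle decomposition of this quotient relative to its $\partial_0$. The covering and the equivariant normal bundle of $X_{(K)}$ are trivial over each handle. Therefore the part of a tubular neighborhood of $X_{(K)}$ which lies over a handle is a $G$-handle of type $K$. Thus the union of the collar and the tubular neighborhood has the required form, and its closed complement is a triad with fewer orbit types.
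\end{proof}

Let $U\to J$ be a $G$-vector bundle over a finite $G$-set. We write $\Fr(U,N)$ for the space of injections $x\colon J\to N$ together with linear injections $U_j\to T_{x_j}N$ for $j\in J$. It is a finite dimensional $G$-manifold. Taking the value and the derivative along the zero section defines a map
\begin{equation}\label{frames}
\Emb(U,N)\longrightarrow\Fr(U,N)
\end{equation}
which is natural for equivariant open embeddings of $N$. It is a $G$-equivalence. The usual proof shrinks an embedding towards the zero section and linearizes it with an exponential map, and for an invariant metric it applies to the fixed points of every subgroup.

\section{The equivariant multiple disjunction Theorem}

\subsection{Disjunction for invariant handles}

We use the following case of \cite[Theorem B]{GK}.

\begin{theorem}[Goodwillie-Klein]\label{GK}
Let $B$ be an $n$-manifold and let $r\geq 2$. Let $D_1,\dots,D_r$ be discs of dimensions $a_i\leq n-3$, whose boundaries are embedded disjointly in $\partial B$. Put $D_S=\coprod_{i\in S}D_i$. The $r$-cube $S\mapsto\Emb(D_S,B)$ of embeddings with the given boundary values is $\big(3-n+\sum_i(n-a_i-2)\big)$-cartesian.
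\end{theorem}

Let $H$ be a subgroup of $G$ and let $P$ be a compact $H$-manifold. Let $Q_1,\dots,Q_r$ be pairwise disjoint, where each $Q_i$ is a finite disjoint union of $H$-handles attached to $P$. Put $Q_S=\bigcup_{i\in S}Q_i$. Let $\mathcal{K}$ be the set of subgroups $K\leq H$ which have a fixed point in every $Q_i$. For $K\in\mathcal{K}$, let $q_i(K)$ be the largest index of a handle of $Q_i$ with a $K$-fixed point.

\begin{theorem}\label{disj}
Suppose that $r\geq 2$, and that $q_i(K)\leq n_K-3$ for all $K\in\mathcal{K}$ and all $i$. Then the $r$-cube $S\mapsto\Emb^H(P\cup Q_S,N)$ is
\[\min_{K\in\mathcal{K}}\Big\{3-n_K+\sum_{i=1}^r\big(n_K-q_i(K)-2\big)\Big\}\]
cartesian.
\end{theorem}

\begin{proof}
If some $Q_i$ is empty, the cube is constant in one direction. Suppose that $Q_1=Q_1'\amalg Q_1''$. As a map of $(r-1)$-cubes in the first direction, our cube is the composite of the cubes for $(P\cup Q_1';Q_1'',Q_2,\dots,Q_r)$ and for $(P;Q_1',Q_2,\dots,Q_r)$. The claimed ranges for these two are at least the claimed range for our cube. By (C2) we can therefore assume that each $Q_i$ is a single $H$-handle, say of type $K_i$ and index $a_i$. We show that the cube is cartesian unless all the $K_i$ are conjugate to one subgroup $K$, and that in this case it is $\big(3-n_K+\sum_i(n_K-a_i-2)\big)$-cartesian. This suffices, since such a $K$ belongs to $\mathcal{K}$ and $q_i(K)=a_i$.

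The first step removes $P$, as in \cite[1.4]{GW}. By (C3) it is enough to prove the range for the cube of fibers of the fibrations $\Emb^H(P\cup Q_S,N)\to\Emb^H(P,N)$ over an embedding $e$. Let $N'$ be the closed complement of an invariant normal disc bundle of $e(P)$, with rounded corners. The map $e$ embeds the $\partial_0Q_i$ disjointly in $\partial N'$. By uniqueness of collars and by shrinking the disc bundle, the cube of fibers is equivalent to the cube $\Emb^H(Q_S,N')$ of equivariant embeddings which agree with $e$ on $\partial_0Q_S$, and which meet $\partial N'$ transversally and only there.

The second step passes to orbit spaces. For $K\leq H$, the points of $N'$ whose isotropy group in $H$ is conjugate to $K$ form a neat submanifold $N'_{(K)}$. It is a finite covering of the manifold $B_K=N'_{(K)}/H$. Every component of $B_K$ has dimension at least $n_K$, because the points with isotropy group exactly $K$ are open in $(N')^K$. Let $B$ be the disjoint union of the $B_K$ over the conjugacy classes of subgroups of $H$. Equivariant embeddings preserve isotropy groups. Hence they send the core $C_i=H/K_i\times D_i$ of $Q_i$ into $N'_{(K_i)}$, and they induce an embedding of the $a_i$-disc $D_i$ in $B_{K_i}$. Let $E(S)$ be the space of embeddings $D_S\to B$ which have the induced boundary values and which send $D_i$ to $B_{K_i}$. We obtain maps of cubes
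\[\Emb^H(Q_S,N')\longrightarrow\Emb^H(C_S,N')\longrightarrow E(S)\]

The first map is a fibration. By uniqueness of tubular neighborhoods, its fiber is equivalent to a product over $i\in S$. The $i$-th factor is the space of equivariant monomorphisms from the normal bundle of $C_i$ in $Q_i$ to its normal bundle in $N'$, with prescribed boundary values. The second map is a covering. Its fiber is the product over $i\in S$ of the sets of equivariant lifts $C_i\to N'_{(K_i)}$ with the prescribed boundary values. Indeed any choice of such lifts is an embedding, since it preserves isotropy groups and covers an embedding. In both cases the $i$-th factor depends only on the $i$-th core. It follows that the square
\[\xymatrix@R=15pt{\Emb^H(Q_S,N')\ar[r]\ar[d]&\prod_{i\in S}\Emb^H(Q_i,N')\ar[d]\\
E(S)\ar[r]&\prod_{i\in S}E(\{i\})}\]
is homotopy cartesian for every $S$. The two $r$-cubes on the right are cartesian, as $r\geq 2$. By (C1) the left-hand map is a cartesian $(r+1)$-cube, and it suffices to prove the range for $E$.

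Let $A_i$ be the set of components of $B_{K_i}$ which contain $\partial D_i$. The cube $E$ maps to the cartesian cube $S\mapsto\prod_{i\in S}A_i$. By (C3) we can therefore prescribe the component of $B$ in which each disc lies. If these components are not all equal, the resulting cube is a product of two cubes, each constant in some direction, and it is cartesian. This is always the case if the $K_i$ are not all conjugate. Otherwise all the discs lie in one component of some $B_K$, of dimension $n\geq n_K\geq a_i+3$. Theorem \ref{GK} gives the range $3-n+\sum_i(n-a_i-2)$, which is increasing in $n$.
\end{proof}

\subsection{Disjunction for $J$-cubes and configuration spaces}\label{secJ}

We now allow the group to permute the directions of the cube. Let $P$ be a compact $G$-manifold, let $Q$ be a finite disjoint union of $G$-handles attached to $P$, and let $Q\to J$ be a continuous $G$-map to a finite $G$-set. Write $Q_T$ for the preimage of $T\subset J$. Conjugation defines a $G$-structure on the cube
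\[Y_T=\Emb(P\cup Q_T,N)\]
If $Q^K$ is non-empty, let $q_K$ be the largest index of a handle with a $K$-fixed point. For $K\leq H$, let $\ell(K,H)$ be the largest $s$ for which there is a chain $K=H_0<\dots<H_s=H$.

\begin{theorem}\label{Jdisj}
Suppose that $q_K\leq n_K-3$ whenever $Q^K\neq\emptyset$. If $|J/H|\geq 2$, the cube $Y$ is
\[\min_{\substack{K\leq H\\ Q^K\neq\emptyset}}\big\{3-n_K+|J/H|(n_K-q_K-2)-\ell(K,H)\big\}\]
cartesian on $H$-fixed points.
\end{theorem}

\begin{proof}
Fix $r\geq 2$, and let $\nu(H)$ be the displayed number with $r$ in place of $|J/H|$. We prove by induction on the order of $H$ that $Y_T^H\to Y[\partial T]^H$ is $\nu(H)$-connected, for every $H$-invariant $T\subset J$ with at least $r$ orbits. Consider the maps
\[Y_T^H\longrightarrow Y[\partial T]^H\longrightarrow Y[\Delta_0]^H\]
of Lemma \ref{orbits}. By part i) of that lemma, the composite is the canonical map of the cube of Theorem \ref{disj} whose directions are the $H$-orbits of $T$. There are at least $r$ of these and $n_K-q_K-2>0$, so the composite is $\nu(H)$-connected.

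Let $S$ be a proper subset of $T$ which meets every orbit. It is not $H$-invariant, so $H_S$ is a proper subgroup of $H$. Moreover $S$ has at least $r$ orbits under $H_S$. By induction $Y_S^{H_S}\to Y[\partial S]^{H_S}$ is $\nu(H_S)$-connected. For $K\leq H_S$ we have $\ell(K,H)\geq\ell(K,H_S)+1$, and thus $\nu(H_S)\geq\nu(H)+1$. By part ii) of the lemma the second map above is $(\nu(H)+1)$-connected. Therefore the first map is $\nu(H)$-connected.
\end{proof}

Taking $P$ empty and $Q=J$ gives a range for configuration spaces. Unlike the range of \cite[\S2.3]{Do1}, it does not involve the connectivity of the fixed point manifolds, and it tends to infinity with the number of orbits.

\begin{cor}
Suppose that $n_K\geq 3$ whenever $J^K\neq\emptyset$. If $|J/H|\geq 2$, the $J$-cube $\conf(J\backslash(-),N)$ is
\[\min_{\substack{K\leq H\\ J^K\neq\emptyset}}\big\{3-n_K+|J/H|(n_K-2)-\ell(K,H)\big\}\]
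cartesian on $H$-fixed points.
\end{cor}

\section{The equivariant Goodwillie-Weiss tower}

\subsection{Polynomial approximations}\label{sectower}

Let $M$ be a compact $G$-manifold of dimension $m$. We consider the topological category of $m$-dimensional $G$-manifolds without boundary and equivariant embeddings. A presheaf is a continuous contravariant functor on this category, with values in spaces or in $G$-spaces. Its value on a compact manifold is by definition its value on the interior. Presheaves send equivariant isotopy equivalences to equivalences. Our main example is the presheaf of $G$-spaces $\Emb(-,N)$, whose $H$-fixed points form the presheaf $\Emb^H(-,N)$.

\begin{defn}
Let $\Disc_k$ be the full subcategory on the total spaces of $G$-vector bundles over finite $G$-sets with at most $k$ orbits. For a presheaf $F$, define
\[T_kF(V)=\mathbb{R}\Hom_{\Disc_k}\big(\Emb^G(-,V),F\big)\qquad\qquad T_\infty F=\holim_kT_kF\]
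Restriction defines maps $\eta_k\colon F\to T_kF$. We write $T_k\Emb(M,N)$ for the $G$-space obtained by evaluating $T_k\Emb(-,N)$ at $M$.
\end{defn}

Thus $T_kF$ is a homotopy right Kan extension. It is again a presheaf, and $T_kF(V)$ is the homotopy limit of the $F(U)$ over the $\infty$-category of equivariant embeddings $U\to V$ with $U$ in $\Disc_k$. The construction $T_k$ commutes with $H$-fixed points and with homotopy fixed points. For the trivial group it is the construction of \cite{BW}, where it is shown to agree with that of \cite{We}.

\begin{prop}\label{poly}
The map $\eta_k$ is an equivalence on the objects of $\Disc_k$. If $A_0,\dots,A_k$ are pairwise disjoint closed invariant subsets of $V$, and $A_S=\bigcup_{i\in S}A_i$, then the cube $S\mapsto T_kF(V\backslash A_S)$ is cartesian.
\end{prop}

\begin{proof}
The first statement is the Yoneda Lemma. Let $U$ be in $\Disc_k$. An equivariant configuration with at most $k$ orbits misses one of the $A_i$. Hence the open sets $\Fr(U,V\backslash A_i)^G$ cover $\Fr(U,V)^G$, and their intersections are the $\Fr(U,V\backslash A_S)^G$. By (\ref{frames}) the map
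\[\hocolim_{S\neq\emptyset}\Emb^G(-,V\backslash A_S)\longrightarrow\Emb^G(-,V)\]
is an equivalence of presheaves on $\Disc_k$. Now map it into $F$.
\end{proof}

The next lemma shows that $T_kF(M)$ is obtained from values of $F$ on $\Disc_k$ by finitely many homotopy pullbacks. We will need this in order to commute $T_k$ with $p$-completion.

\begin{lemma}\label{finite}
Let $\mathcal{C}$ be a class of $G$-manifolds which is closed under equivariant isotopy equivalence, and which contains the objects of $\Disc_k$ that embed equivariantly in $M$. Suppose that $V$ belongs to $\mathcal{C}$ whenever there are $A_0,\dots,A_k$ as in \ref{poly} such that $V\backslash A_S$ belongs to $\mathcal{C}$ for all $S\neq\emptyset$. Then $\mathcal{C}$ contains the interior of $M$.
\end{lemma}

\begin{proof}
We show that $\mathcal{C}$ contains the interior $V$ of every $G$-handlebody $P$ which embeds equivariantly in $M$. We use lexicographic induction on the numbers of handles of index $m,m-1,\dots,0$.

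Suppose that all the handles have index $0$. If there are at most $k$ of them, then $V$ is in $\Disc_k$. Otherwise take the $A_i$ to be the interiors of $k+1$ of the handles.

If there is a handle of positive index, let $Q=G\times_K(D^q\times D(W))$ be the last one to be attached. Any later handles have index $0$, so they are disjoint from $Q$. Choose distinct interior points $x_0,\dots,x_k$ of $D^q$, and let $A_i$ be the intersection of $V$ with $G\times_K(\{x_i\}\times D(W))$. A $q$-disc with $s\geq 1$ holes is obtained from a collar on $S^{q-1}$ by attaching $s-1$ handles of index $q-1$. Hence for $S\neq\emptyset$ the manifold $V\backslash A_S$ is isotopy equivalent to the interior of a handlebody in which $Q$ is replaced by $|S|-1$ handles of index $q-1$. It belongs to $\mathcal{C}$ by induction.
\end{proof}

\subsection{The convergence Theorem}\label{secconv}

Choose a decomposition of $M$ into $G$-handles. If $M^K$ is non-empty, let $q_K\leq\dim M^K$ be the largest index of a handle with a $K$-fixed point.

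\begin{theorem}\label{conv}
Let $k\geq 1$ and $H\leq G$. Let $\mathcal{F}$ be the set of subgroups $K\leq H$ such that $M^K$ has more than $k$ points, and suppose that $q_K\leq n_K-3$ for all $K\in\mathcal{F}$. Then the map $\eta_k\colon\Emb^H(M,N)\to(T_k\Emb(M,N))^H$ is
\[\min_{K\in\mathcal{F}}\big\{k(n_K-q_K-2)-q_K+1\big\}\]
connected.
\end{theorem}

From now on we say that $(M,N)$ has \emph{codimension three on fixed points} if the handles can be chosen so that for every $K$ either $M^K$ is finite or $q_K\leq n_K-3$. This is implied by the condition of the introduction.

\begin{cor}\label{convinf}
If $(M,N)$ has codimension three on fixed points, the connectivity of $\eta_k$ on the fixed points of every subgroup tends to infinity with $k$. In particular $\Emb(M,N)\to T_\infty\Emb(M,N)$ is a $G$-equivalence.
\end{cor}

\begin{rem}
The proof of \cite[2.3]{GW} lowers the index of the top handles by one, at the price of a homotopy limit over a punctured $(k+1)$-cube. That limit costs $k$ in connectivity. Equivariantly this loss affects the terms of all the subgroups, whereas lowering the index improves only those which fix a point of the handle. We avoid the problem by proving a statement about cubes, in which only the subgroups that fix a point in every direction contribute.
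\end{rem}

\begin{proof}[Proof of \ref{conv}]
Let $F=\Emb^H(-,N)$. Call a codimension zero $G$-handle in $M$ \emph{admissible} if its index is at most $q_K$ whenever it has a $K$-fixed point. Let $P\subset M$ be a handlebody made of admissible handles. Let $0\leq r\leq k+1$, and let $Q_1,\dots,Q_r\subset M$ be disjoint admissible handles attached to $P$, of indices $a_1,\dots,a_r$. We write $Z(P;Q_1,\dots,Q_r)$ for the $(r+1)$-cube
\[F(P\cup Q_S)\longrightarrow T_kF(P\cup Q_S)\qquad\qquad S\subset\{1,\dots,r\}\]
We claim that it is $c(Q_1,\dots,Q_r)$-cartesian, where
\[c(Q_1,\dots,Q_r)=\min_K\Big\{3-n_K+\sum_{i=1}^r(n_K-a_i-2)+(k+1-r)(n_K-q_K-2)\Big\}\]
and $K$ runs over the subgroups in $\mathcal{F}$ which have a fixed point in every $Q_i$. The theorem is the case $r=0$ and $P=M$. If $Q_{r+1}$ is a further admissible handle, then $a_{r+1}\leq q_K$ for every $K$ which fixes one of its points. Therefore
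\begin{equation}\label{mono}
c(Q_1,\dots,Q_r,Q_{r+1})\geq c(Q_1,\dots,Q_r)
\end{equation}
We prove the claim by downward induction on $r$. For fixed $r$ we use induction on $\sum_i a_i$, and when this sum is zero on the number of handles of $P$.

Suppose first that $r=k+1$. A subgroup of $H$ with a fixed point in every $Q_i$ has more than $k$ fixed points in $M$, so it belongs to $\mathcal{F}$. Each $Q_i$ is a disjoint union of $H$-handles of index $a_i$. By Theorem \ref{disj} the cube $F(P\cup Q_S)$ has the claimed range. The cube $T_kF(P\cup Q_S)$ is cartesian by \ref{poly}, applied to the interior of $P\cup Q_1\cup\dots\cup Q_{k+1}$ and its intersections with the $Q_i$. The claim follows from (C1).

Now let $r\leq k$, and abbreviate $c=c(Q_1,\dots,Q_r)$. Suppose that all the $a_i$ are zero, so that the $Q_i$ are disjoint from $P$. If $P$ is empty, the interior of each $Q_S$ is in $\Disc_k$, and the cube is cartesian by \ref{poly}. Otherwise write $P=P'\cup Q_{r+1}$, where $Q_{r+1}$ is the last handle of $P$. The map
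\[Z(P;Q_1,\dots,Q_r)\longrightarrow Z(P';Q_1,\dots,Q_r)\]
is the cube $Z(P';Q_1,\dots,Q_{r+1})$. It is $c$-cartesian by the downward induction and (\ref{mono}). Its target is $c$-cartesian by the induction on the number of handles. By (C1) so is its source.

Finally suppose that some index is positive, say $a_1>0$. Write the disc of $Q_1$ as $D^{a_1-1}\times[-2,2]$, and cut the interval at $-1$ and $1$. Since the isotropy group acts trivially on this disc, we obtain an equivariant decomposition
\[Q_1=Q^-\cup Q^0\cup Q^+\]
Here $Q^0$ is a handle of index $a_1-1$ attached to $P$, and $Q^\pm$ are disjoint handles of index $a_1$ attached to $P^0=P\cup Q^0$. All three have the same type as $Q_1$, and so they are admissible. Each of $Q^\pm$ cancels $Q^0$. That is, the inclusions $P\subset P^0\cup Q^\pm$ are equivariant isotopy equivalences, by isotopies supported away from $Q_2,\dots,Q_r$. Write $Z(A)$ for $Z(A;Q_2,\dots,Q_r)$, and consider the diagram of $r$-cubes
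\[\xymatrix@R=17pt{Z(P\cup Q_1)\ar[r]\ar[d]_\alpha&Z(P^0\cup Q^+)\ar[d]^\beta\\
Z(P^0\cup Q^-)\ar[r]_-\delta&Z(P^0)\ar[r]_-\gamma&Z(P)}\]
The composites $\gamma\beta$ and $\gamma\delta$ are vertexwise equivalences. The map $\gamma$ is the cube $Z(P;Q^0,Q_2,\dots,Q_r)$. Replacing $Q_1$ by $Q^0$ leaves the set of subgroups in the minimum unchanged, and raises every term by one. Hence $\gamma$ is $(c+1)$-cartesian by the induction on $\sum_ia_i$, and $\beta$ is $c$-cartesian by (C2). The square is the cube $Z(P^0;Q^-,Q^+,Q_2,\dots,Q_r)$, which is $c$-cartesian by the downward induction and (\ref{mono}). By (C1) the map $\alpha$ is $c$-cartesian. Therefore so is $\gamma\delta\alpha$, which is the cube $Z(P;Q_1,\dots,Q_r)$.
\end{proof}

\section{The Sullivan conjecture for embedding spaces}

In this section $G$ is a finite $p$-group, and $X\cp$ is the Bousfield-Kan $\mathbb{F}_p$-completion \cite{BK}. We use the following theorem of Carlsson \cite{Ca}, see also \cite{DMN,La}. It applies to smooth $G$-manifolds, since they admit equivariant triangulations \cite{Il}.

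\begin{theorem*}[Generalized Sullivan conjecture]
For every finite dimensional $G$-CW-complex $X$, the natural map $(X^G)\cp\to(X\cp)^{hG}$ is an equivalence.
\end{theorem*}

Corollary \ref{convinf} writes $\Emb(M,N)$ as a homotopy limit of the finite dimensional $G$-manifolds $\Fr(U,N)$. It does so on fixed points and on underlying spaces at once, and over the same indexing category. Both $(-)^G$ and $(-)^{hG}$ commute with this limit. Completion does not commute with homotopy limits in general, and to deal with it we need to control fundamental groups.

\subsection{Spaces of framed configurations}

\begin{lemma}\label{pi1}
Let $U\to J$ be a $G$-vector bundle over a finite $G$-set, and let $X=\Fr(U,N)$. Suppose that for the isotropy groups $K$ of $J$ no component of $N_K$ is a surface.
\begin{enumerate}[label=\roman*)]
\item Suppose that the components of these $N_K$ are $\pi_1$-injective in $N$. Then for every $x\in X^G$, the covering of $(X^G)_x$ defined by the kernel of $\pi_1(X^G,x)\to\pi_1(X,x)$ is nilpotent.
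\item Suppose that the components of these $N_K$ are simply connected, and that $N$ is the interior of a compact $G$-manifold. Then the components of $X^G$ are nilpotent, with finitely generated homotopy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C(J)=\Emb^G(J,N)$. If $J=J'\amalg G/K$, restriction $C(J)\to C(J')$ is a fiber bundle over each component, by isotopy extension. Its fiber $N_K'$ is the complement of a finite set in $N_K$. Since no component of $N_K$ has dimension two, $N'_K\to N_K$ is $\pi_1$-injective at every basepoint.

In case i), we claim that $C(J)\to\map(J,N)$ is $\pi_1$-injective. By induction on the number of orbits, an element of the kernel is trivial in $\pi_1C(J')$. It therefore comes from $\pi_1N_K'$. This group injects into $\pi_1N$, so the element is trivial.

In case ii), the components of $N_K'$ are simply connected. They have the homotopy type of finite complexes by \cite{Il}, so their homotopy groups are finitely generated. By induction, the components of $C(J)$ are simply connected and have finitely generated homotopy groups.

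The map $X^G\to C(J)$ is also a fiber bundle over each component. Its fiber is a product of spaces of equivariant linear injections. By Schur's Lemma it is equivalent to a product of real, complex and quaternionic Stiefel manifolds. Each component of a Stiefel manifold is simply connected or a Lie group, so the components of the fiber are simple spaces with finitely generated homotopy groups.

Consider a fibration with connected simple fiber and simply connected base. The fundamental group of the total space is a quotient of that of the fiber. It is therefore abelian, and it acts trivially on the homotopy groups of the fiber and of the base. Thus the total space is nilpotent. This proves ii). It also shows that the covering of $(X^G)_x$ defined by the kernel of $\pi_1X^G\to\pi_1C(J)$ is nilpotent. In case i) this kernel contains the kernel of $\pi_1X^G\to\pi_1X$, by the claim above. A connected covering of a nilpotent space is nilpotent, and i) follows.
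\end{proof}

\subsection{Completions of embedding spaces}\label{seccomp}

\begin{theorem}\label{sullivan}
Let $M$ be a compact $G$-manifold such that $(M,N)$ has codimension three on fixed points. Suppose that $N$ is simply connected, of dimension at least three, and the interior of a compact $G$-manifold. Suppose that for every isotropy group $K$ of $M$ the components of $N_K$ are simply connected and are not surfaces. Let $e$ be an equivariant embedding. Then $\Emb^G(M,N)_e$ and $\Emb(M,N)_e$ are nilpotent with finitely generated homotopy groups, and
\[\big(\Emb^G(M,N)_e\big)\cp\longrightarrow\Big(\big(\Emb(M,N)_e\big)\cp\Big)^{hG}\]
is an equivalence onto a path component.
\end{theorem}

\begin{ex}
Let $M$ be any compact $G$-manifold. Let $N$ be a real representation in which every irreducible summand has multiplicity at least three, and with $\dim N^G\geq\dim M+3$. A non-empty stratum $N_K$ is the complement in $N^K$ of finitely many linear subspaces of codimension at least three, so it is simply connected. Thus the theorem applies.
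\end{ex}

We call a map $f\colon X\to Y$ a \emph{componentwise completion} if for every $x\in X$ the component $X_x$ is nilpotent with finitely generated homotopy groups, and $X_x\to Y_{f(x)}$ is a $p$-completion. Nothing is required of $\pi_0f$. The closure properties of this notion are proved in \ref{complim}.

\begin{proof}[Proof of \ref{sullivan}]
Let $F=\Emb(-,N)$, and let $F^H$ be its presheaf of $H$-fixed points. We write $(F^H)\cp$ for the objectwise completion of $F^H$ on the categories $\Disc_k$. We first show that, for $H=1$ and for $H=G$, the composite
\begin{equation}\label{comp}
\Emb^H(M,N)\longrightarrow T_\infty(F^H)(M)\longrightarrow T_\infty\big((F^H)\cp\big)(M)
\end{equation}
is a componentwise completion.

Fix $k$, and let $\mathcal{C}$ be the class of $G$-manifolds $V$ for which $T_k(F^H)(V)\to T_k((F^H)\cp)(V)$ is a componentwise completion. If an object $U\to J$ of $\Disc_k$ embeds equivariantly in $M$, the isotropy groups of $J$ are isotropy groups of $M$. Then $U$ belongs to $\mathcal{C}$, by (\ref{frames}) and by \ref{pi1} ii) for the group $H$. A homotopy limit over a punctured cube is an iterated homotopy pullback. Hence \ref{poly} and \ref{complim} i) show that $\mathcal{C}$ satisfies the hypotheses of Lemma \ref{finite}, and so it contains the interior of $M$. By \ref{convinf} the connectivity of $\Emb^H(M,N)\to T_k(F^H)(M)$ tends to infinity. It follows from \ref{complim} ii) that (\ref{comp}) is a componentwise completion. This includes the statement about nilpotence and finite generation.

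Put $E=\Emb(M,N)$ and $\widehat{E}=T_\infty(F\cp)(M)$. The map $E\to\widehat{E}$ is compatible with the $G$-actions. By the case $H=1$ it restricts to a $p$-completion $E_e\to\widehat{E}_e$ between invariant components. Therefore the equivariant maps
\[(E_e)\cp\longrightarrow(\widehat{E}_e)\cp\longleftarrow\widehat{E}_e\]
are equivalences of underlying spaces. They identify $((E_e)\cp)^{hG}$ with $(\widehat{E}_e)^{hG}$, which is a union of components of $\widehat{E}^{hG}$.

By (\ref{frames}) and the Sullivan conjecture for $\Fr(U,N)$, the natural map $(F^G)\cp\to(F\cp)^{hG}$ is an equivalence on every $\Disc_k$. This gives equivalences
\[T_\infty\big((F^G)\cp\big)(M)\stackrel{\simeq}{\longrightarrow}T_\infty\big((F\cp)^{hG}\big)(M)\simeq\widehat{E}^{hG}\]
By naturality they identify the map (\ref{comp}) for $H=G$ with $E^G\to E^{hG}\to\widehat{E}^{hG}$. Hence $(E^G)_e\to((E_e)\cp)^{hG}$ is a $p$-completion onto a component. The map of the statement extends it over $((E^G)_e)\cp$. It is therefore a mod $p$ homology equivalence between $p$-complete nilpotent spaces onto that component, and thus an equivalence.
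\end{proof}

\subsection{Mod $p$ homotopy groups and the classical tower}\label{secmodp}

Without simple connectivity the components of an embedding space need not be nilpotent, and we work with mod $p$ homotopy groups. Let $L=S^1\cup_pD^2$ be the Moore space, so that $\pi_n(X;\Z/p)=\pi_{n-2}\map_\ast(L,X)$.

\begin{defn}
A map is \emph{$L$-null} if $\map_\ast(L,\Phi)$ is contractible for each of its homotopy fibers $\Phi$ and each basepoint of $\Phi$.
\end{defn}

Explicitly, $\pi_n\Phi$ is uniquely $p$-divisible for $n\geq 2$, and $\pi_1\Phi$ has no element of order $p$. An $L$-null map induces isomorphisms on $\pi_n(-;\Z/p)$ for $n\geq 3$, at every basepoint. The $L$-null maps are exactly the maps which are homotopically right orthogonal to $L\to\ast$. Consequently they are closed under composition and under arbitrary homotopy limits, and if $g$ and $gf$ are $L$-null then so is $f$.

\begin{theorem}\label{modp}
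Let $M$ be a compact $G$-manifold. Suppose that for every isotropy group $K$ of $M$ the components of $N_K$ are $\pi_1$-injective in $N$ and are not surfaces. Then
\[\big(T_\infty\Emb(M,N)\big)^G\longrightarrow\big(T_\infty\Emb(M,N)\big)^{hG}\]
is $L$-null. If moreover $(M,N)$ has codimension three on fixed points, then
\[\Emb^G(M,N)\longrightarrow\Emb(M,N)^{hG}\]
is $L$-null, and in particular an isomorphism on $\pi_n(-;\Z/p)$ for $n\geq 3$.
\end{theorem}

\begin{proof}
The first map is a homotopy limit of the maps $\Emb^G(U,N)\to\Emb(U,N)^{hG}$, where $U$ is an object of some $\Disc_k$ which embeds equivariantly in $M$. Each of these is $L$-null by (\ref{frames}), Lemma \ref{pi1} i) and Proposition \ref{cover}. Hence so is their limit. Under the codimension hypothesis the two maps of the statement are equivalent, by \ref{convinf}.
\end{proof}

\begin{cor}\label{classical}
Let $M$ be a compact manifold and let $N$ be a manifold of dimension different from two, both with the trivial action. Let $V$ be a $G$-representation with $V^G=0$ and $\dim N+\dim V\geq\dim M+3$. There is a natural $L$-null map
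\[T_\infty\Emb(M,N)\longrightarrow\Emb(M,N\times V)^{hG}\]
whose source is the limit of the classical Goodwillie-Weiss tower.
\end{cor}

\begin{proof}
The only isotropy group of $M$ is $G$, and the stratum $(N\times V)_G=N$ is $\pi_1$-injective in $N\times V$. Thus the first part of Theorem \ref{modp} applies to the pair $(M,N\times V)$. An object $U$ of $\Disc_k$ which embeds equivariantly in $M$ has the trivial action, and then $\Emb^G(U,N\times V)=\Emb(U,N)$. Hence $(T_\infty\Emb(M,N\times V))^G$ is the limit of the classical tower of $\Emb(M,N)$. By Theorem \ref{conv} for $H=1$, the $G$-map $\Emb(M,N\times V)\to T_\infty\Emb(M,N\times V)$ is an equivalence of underlying spaces. It is therefore an equivalence on homotopy fixed points.
\end{proof}

\begin{rem}
In the situation of \ref{classical} we have $\Emb^G(M,N\times V)=\Emb(M,N)$. The map from fixed points to homotopy fixed points is therefore $L$-null if and only if $\Emb(M,N)\to T_\infty\Emb(M,N)$ is. For these actions, the mod $p$ Sullivan conjecture is equivalent to the mod $p$ convergence of embedding calculus on the fixed point manifolds. This explains the role of the codimension hypothesis in \ref{modp}.
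\end{rem}

\appendix
\section{Appendix}

\subsection{Completions of homotopy limits}

We record the closure properties used in \S\ref{seccomp}. They are standard in nature, and Dror Farjoun \cite{DF} proves a related result without finiteness assumptions. We use the following facts from \cite{BK} and \cite{MP}. Pro-$p$ completion is exact on finitely generated nilpotent groups. A map from a nilpotent space with finitely generated homotopy groups to a nilpotent space is a $p$-completion precisely when it induces the pro-$p$ completion on every homotopy group. The components of a homotopy pullback of nilpotent spaces are nilpotent.

\begin{prop}\label{complim}
\begin{enumerate}[label=\roman*)]
\item A homotopy pullback of componentwise completions is a componentwise completion.
\item Let $X_k\to Y_k$ be a map of towers which consists of componentwise completions. Let $X\to X_k$ be compatible maps whose connectivity tends to infinity. Then $X\to\holim_kY_k$ is a componentwise completion.
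\end{enumerate}
\end{prop}

\begin{proof}
For i), let $W$ be the homotopy pullback of $X\to A\leftarrow X'$. Choose a basepoint in $W$, and restrict all the spaces to the corresponding components. The Mayer-Vietoris sequence shows that the homotopy groups of $W$ are finitely generated. Together with the five lemma, it shows that the map of pullbacks induces the completion on $\pi_n$ for $n\geq 2$. The group $\pi_1W$ is an extension of $\pi_1X\times_{\pi_1A}\pi_1X'$ by the cokernel of $\pi_2X\times\pi_2X'\to\pi_2A$. It remains to see that completion preserves this pullback of groups.

More generally, let $f,g\colon\Gamma\to\Lambda$ be homomorphisms of finitely generated nilpotent groups. Choose a central series $\Lambda=\Lambda_0\supset\dots\supset\Lambda_s=1$, and let $\Gamma_i$ be the subgroup on which $f$ and $g$ agree modulo $\Lambda_i$. Then $x\mapsto f(x)g(x)^{-1}$ is a homomorphism $\Gamma_i\to\Lambda_i/\Lambda_{i+1}$ with kernel $\Gamma_{i+1}$. By exactness and induction on $i$, the completion of $\Gamma_i$ is the subgroup on which the completions of $f$ and $g$ agree modulo the completion of $\Lambda_i$. For $i=s$ this says that completion preserves equalizers, and hence pullbacks.

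For ii), choose $x\in X$. For each $n\geq 1$ the tower $\pi_n(X_k,x)$ is eventually constant with value $\pi_n(X,x)$. Hence the tower $\pi_n(Y_k,x)$ is eventually constant with value the completion of this group. By the Milnor sequence this is $\pi_n(\holim_kY_k,x)$. The actions of the fundamental groups are nilpotent, since in each degree they agree with those at a finite stage.
\end{proof}

\subsection{Homotopy fixed points and coverings}

Let $G$ be a finite $p$-group. The following form of the Sullivan conjecture was used in \S\ref{secmodp}.

\begin{prop}\label{cover}
Let $X$ be a $G$-manifold. Suppose that for every $x\in X^G$ the covering of $(X^G)_x$ defined by the kernel of $\pi_1(X^G,x)\to\pi_1(X,x)$ is nilpotent. Then $X^G\to X^{hG}$ is $L$-null.
\end{prop}

\begin{proof}
We first observe that $Y\to Y\cp$ is $L$-null for every nilpotent space $Y$. For $Y=K(A,n)$ the homotopy groups of the fiber are $\Hom(\Z[1/p],A)$ and $\Ext(\Z[1/p],A)$, which are uniquely $p$-divisible. In general $Y$ is the limit of a tower of principal fibrations refining its Postnikov tower. Completion preserves these fibrations and their limit \cite{BK}, and $L$-null maps are closed under homotopy limits.

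Fix $x\in X^G$. Let $\widetilde{X}$ be the universal covering of the component of $x$, with the lifted action which fixes a point $\tilde{x}$ over $x$. The homotopy fibers of $\widetilde{X}\to X$ are discrete, and for a discrete $G$-set the fixed points and the homotopy fixed points agree. Hence the square
\[\xymatrix@R=15pt{\widetilde{X}^G\ar[r]\ar[d]&\widetilde{X}^{hG}\ar[d]\\
X^G\ar[r]&X^{hG}}\]
is homotopy cartesian. The component $Y$ of $\tilde{x}$ in $\widetilde{X}^G$ is the nilpotent covering of the statement. Consider the maps
\[Y\longrightarrow\widetilde{X}^{hG}\longrightarrow(\widetilde{X}\cp)^{hG}\simeq(\widetilde{X}^G)\cp\]
where the equivalence is the Sullivan conjecture for the manifold $\widetilde{X}$. The composite is $Y\to Y\cp$ followed by the inclusion of a component, so it is $L$-null. The second map is a homotopy limit of the $L$-null map $\widetilde{X}\to\widetilde{X}\cp$. It follows that the first map is $L$-null.

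By the square above, the homotopy fiber of $X^G\to X^{hG}$ over the image of $x$ has the required property at the basepoint defined by $x$. As $x$ varies, these basepoints account for all the components of all the homotopy fibers.
\end{proof}

\end{document}
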